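# The Minimal Exponent of a Theta Divisor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using the Fourier–Mukai transform and Hodge modules, we prove that the theta divisor of an indecomposable principally polarized abelian variety has minimal exponent at least $3/2$. Equality holds exactly when its singular locus has codimension three in the abelian variety.

## Introduction

Let $(A,\Theta)$ be an indecomposable principally polarized complex abelian variety of dimension $g\ge2$, with $\Theta$ symmetric. We write $\theta=[\Theta]$, $\Theta_a=\Theta+a$, and
$$w_j=\theta^{g-j}/(g-j)!$$
for the minimal class of dimension $j$. If $f$ is a local equation of $\Theta$ at $x$, the *minimal exponent* $\tilde\alpha_x(\Theta)$ is the negative of the largest root of $b_{f,x}(s)/(s+1)$, where $b_{f,x}$ is the local Bernstein–Sato polynomial. It is $\infty$ at a smooth point. We put $\tilde\alpha(\Theta)=\min_x\tilde\alpha_x(\Theta)$.

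J. Kollár [11] proved that $(A,\Theta)$ is log canonical, that is, $\tilde\alpha(\Theta)\ge1$. L. Ein and R. Lazarsfeld [7] proved that $\Theta$ is normal with rational singularities, which by [21] means $\tilde\alpha(\Theta)>1$. For a hyperelliptic Jacobian of dimension at least three one has $\tilde\alpha(\Theta)=3/2$, and this is conjectured to be the smallest possible value. See C. Schnell and R. Yang [23]. We prove the conjectured bound.

**0.1. Theorem.** *We have $\tilde\alpha(\Theta)\ge3/2$. Equality holds if and only if $\operatorname{Sing}\Theta$ has a component of codimension $3$ in $A$.*

Nothing is assumed on the singular locus, and $A$ need not be simple. Equality is also expected to characterize hyperelliptic Jacobians. We do not prove this. Theorem (0.1) shows that it is equivalent to the older conjecture that $\dim\operatorname{Sing}\Theta=g-3$ characterizes them.

Ein and Lazarsfeld showed that the points of multiplicity at least $m\ge2$ on $\Theta$ have codimension at least $m+1$ in $A$. From (0.1) and (1.1.2) we get:

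**0.2. Corollary.** *For $m\ge2$, the set $\{x:\operatorname{mult}_x\Theta\ge m\}$ has codimension at least $3m/2$ in $A$.*

The proof also describes the locus where the minimal exponent is small.

**0.3. Theorem.** *If $\tilde\alpha(\Theta)<2$, then $\{x:\tilde\alpha_x(\Theta)<2\}$ is an irreducible Cohen–Macaulay subvariety of minimal class (possibly a point).*

In particular, the hyperelliptic characterization would follow from O. Debarre's conjecture on minimal classes [5].

Call a nonzero ideal sheaf $I\subset\mathcal O_A$ *regular* if
$$H^i(A,I(2\Theta)\otimes P)=0\qquad\text{for all } i>0,\ P\in\operatorname{Pic}^0(A).$$
M. Mustaţă and M. Popa [14] showed that the first Hodge ideal of $\Theta$ is regular. They combined this with the symmetry of the divisors in $|2\Theta|$ to bound multiplicities when $\Theta$ has isolated singularities. We use that symmetry in a family, and obtain the following.

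**0.4. Theorem.** *Let $Z$ be a nonempty subscheme of dimension $e$ defined by a regular ideal $I$. Then $I(\Theta)$ is a GV-sheaf, $Z$ is Cohen–Macaulay of pure dimension, and*
$$\operatorname{ch}(\mathcal O_Z(\Theta))=w_0+w_1+\dots+w_e .$$

This gives some of the implications conjectured by G. Pareschi and M. Popa [16], who had deduced minimality of the class from generic vanishing for geometrically nondegenerate subschemes.

We apply (0.4) to the center of minimal exponent introduced in [23], where the case of a one-dimensional center is studied. If the center has positive dimension and codimension $c$, then (0.4) determines the degree of its canonical class, and semipositivity gives $\tilde\alpha(\Theta)\ge2c/(c+1)$. If the center is a point, we apply (0.4) to further ideals, obtained by cutting down the larger centers through this point. We then conclude with an archimedean zeta function in two variables.

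In §1 we review the $V$-filtration and prove two local lemmas. Theorem (0.4) is proved in §2, Theorem (0.3) in §3, and Theorem (0.1) in §4.

## 1. Review on the $V$-Filtration

**1.1.** *The ideals $\tilde V^\beta$.* Let $f$ be a nonconstant function on a smooth variety $X$. Let $\mathcal B_f=\bigoplus_{j\ge0}\mathcal O_X\partial_t^j\delta$ be the direct image of $\mathcal O_X$ by the graph of $f$. It has the Hodge filtration $F$ by the order in $\partial_t$, and the filtration $V$ of Kashiwara and Malgrange, indexed so that $\partial_tt-a$ is nilpotent on $\operatorname{Gr}_V^a$. By [3], $\mathcal O_X\delta\subset V^a\mathcal B_f$ for $a\le\operatorname{lct}(f)$. So for $1<\beta\le1+\operatorname{lct}(f)$, the microlocal $V$-filtration of M. Saito is given by
$$\tilde V^\beta=\{h\in\mathcal O_X:\ h\partial_t\delta\in V^{\beta-1}\mathcal B_f\}.\tag{1.1.1}$$
This ideal contains $f$ and its partial derivatives. It is trivial at $x$ if and only if $\tilde\alpha_x(f)\ge\beta$. If $\operatorname{lct}(f)=1$, then $\tilde V^2$ is the Hodge ideal $I_1$, since the two ideals contain $f$ and agree modulo $f$. See [22], [15]. We write $\tilde V^\beta\omega_X=\tilde V^\beta\cdot\omega_X$.

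We will use two inequalities. If $f$ has multiplicity at least $m\ge2$ along a subvariety of codimension $c$, then at each point $x$ of it we have, by [15],
$$\tilde\alpha_x(f)\le c/m.\tag{1.1.2}$$
If $H$ is a general hypersurface through a singular point $x$, then by [6],
$$\tilde\alpha_x(f|_H)\ge\tilde\alpha_x(f)-1/\operatorname{mult}_xf.\tag{1.1.3}$$

**1.2.** *Lowest Hodge pieces.* Assume $1<\beta<1+\operatorname{lct}(f)$. Consider $\mathcal N=\operatorname{Gr}_V^{\beta-1}\mathcal B_f$ as a right $\mathcal D_X$-module, with its monodromy filtration $W$. The image of $F_0\mathcal B_f$ in $\mathcal N$ is zero, and the next step of the Hodge filtration is $\operatorname{Gr}^\beta_{\tilde V}\omega_X$. For a subquotient $\mathcal M$ of $\mathcal N$, we denote this step by $F\mathcal M$.

By [19], each $\operatorname{Gr}^W_j\mathcal N$ is a direct factor of a polarizable Hodge module, and decomposes by strict support. Let $\mathcal M$ be the factor with strict support $Z$, and assume $G:=F\mathcal M\ne0$. On a smooth dense open subset $Z^\circ\subset Z$ we have $G=\omega_{Z^\circ}\otimes\mathcal L$. Here $\mathcal L$ is the smallest Hodge bundle of a polarized complex variation of Hodge structure with quasi-unipotent local monodromy. Let $\pi:Y\to Z$ be a resolution with simple normal crossing boundary. Then
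$$G=\pi_*(\omega_Y\otimes\overline{\mathcal L}),\tag{1.2.1}$$
where $\overline{\mathcal L}$ is induced by the Deligne extension with residues in $(-1,0]$. Equivalently, $G$ consists of the sections over $Z^\circ$ which are locally $L^2$ on $Z$ for the Hodge metric. See [20], [24]. In particular $G$ is a torsion-free $\mathcal O_Z$-module.

Now let $f$ run through the local equations of $\Theta$, and trivialize $\omega_A$. Replacing $f$ by $vf$, with $v$ a unit, changes $\operatorname{Gr}^W\mathcal N$ by an isomorphism which acts on the lowest Hodge piece as $v^{-\beta}$. Hence the sheaves $G$ are defined globally, and are the lowest pieces of twisted Hodge modules [23]. After pulling back by an isogeny under which $\beta\Theta$ becomes the class of a line bundle, $G\otimes\mathcal O(\beta\Theta)$ is the lowest piece of an untwisted polarizable complex Hodge module.

Since $\beta<2$, Saito's vanishing theorem, in the form given in [23], yields
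$$H^i(A,G(2\Theta)\otimes P)=0\qquad(i>0,\ P\in\operatorname{Pic}^0(A)).\tag{1.2.2}$$
Suppose that $G$ has rank one, and write $\omega_Y\otimes\overline{\mathcal L}=\mathcal O_Y(L)$. Up to logarithmic factors, a local generator of $\overline{\mathcal L}$ has Hodge norm $\prod|y_i|^{-b_i}$, where $y_i=0$ are the boundary components and $b_i\in[0,1)\cap\mathbb Q$. Let $B$ be the boundary divisor with coefficients $b_i$. Then
$$L\equiv K_Y+B+M-\beta\,\pi^*\theta,\qquad M\text{ nef}.\tag{1.2.3}$$
Indeed, on a finite cover which removes the twist and makes the monodromy unipotent, $M$ becomes the canonical extension of a smallest Hodge bundle. This is nef by the semipositivity theorem [10], [8], [2].

**1.3. Lemma.** *Let $\ell$ be part of a coordinate system on $X$, let $\rho:X_k\to X$ be the cover $u^k=\ell$, and put $f_k=f\circ\rho$. Assume that $0<\beta-1<\min(\operatorname{lct}f,\operatorname{lct}f_k)$.*

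(i) *We have $\rho^*\tilde V^\beta\omega_X\subset\tilde V^\beta\omega_{X_k}$.*

(ii) *Let $\mathcal M\subset\operatorname{Gr}_j^W\mathcal N$ be the factor with strict support $Z\not\subset\{\ell=0\}$. Let $\sigma$ be a section of $F\mathcal M$ such that $|\ell|^{-a/k}\sigma$ is locally $L^2$, where $a\in\mathbb N$. Then $\sigma$ is locally represented by a form $\omega\in\tilde V^\beta\omega_X$ such that $u^{-a}\rho^*\omega\in\tilde V^\beta\omega_{X_k}$.*

*Proof.* We use right $\mathcal D$-modules. The trace of top forms induces a split surjection $\rho_+\mathcal B_{f_k}\to\mathcal B_f$, compatible with $F$ and $V$. The direct image is bistrict for these filtrations [19, 3.3.17]. Hence
$$F_1V^{\beta-1}\mathcal B_f=\operatorname{Tr}(F_1V^{\beta-1}\mathcal B_{f_k})+F_0\mathcal B_f\cdot F_1\mathcal D_X .$$
Taking the coefficient of $\partial_t$, we get
$$\tilde V^\beta\omega_X=\operatorname{Tr}(\tilde V^\beta\omega_{X_k})+df\wedge\Omega_X^{\dim X-1}.$$
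The pull-back of the second term lies in $\tilde V^\beta\omega_{X_k}$ by (1.1). So does that of the first, because $\rho^*\operatorname{Tr}=\sum_{\zeta\in\mu_k}\zeta^*$ and $\tilde V^\beta\omega_{X_k}$ is $\mu_k$-stable. This proves (i).

Let $\mathcal N_k=\operatorname{Gr}_V^{\beta-1}\mathcal B_{f_k}$. Let $\mathcal M_k\subset\operatorname{Gr}^W_j\mathcal N_k$ be the sum of the factors whose strict supports are the components of $\rho^{-1}Z$. Outside $u=0$ it is the étale pull-back of $\mathcal M$. The section $u^{-a}\rho^*\sigma$ is locally $L^2$, so it belongs to $F\mathcal M_k$. Represent it by $\omega'\in\tilde V^\beta\omega_{X_k}$, and put $\omega=k^{-1}\operatorname{Tr}(u^a\omega')$.

The trace respects $W$ and the decomposition by strict support. So $\omega$ represents a section of $F\mathcal M$. This section equals $\sigma$ outside $\ell=0$, and therefore everywhere. Finally
$$u^{-a}\rho^*\omega=k^{-1}\sum_{\zeta\in\mu_k}\zeta^a\zeta^*\omega'\in\tilde V^\beta\omega_{X_k}.\qquad\square$$

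**1.4. Lemma.** *Let $h\in\tilde V^\beta$, with $1<\beta\le1+\operatorname{lct}(f)$. Then the meromorphic family of distributions $h|f|^{2s}$ has no pole in the interval $(-\beta,-1)$.*

*Proof.* Identify $\delta$ with $f^s$, so that $s=-\partial_tt$ and $v:=h\partial_t\delta=-shf^{s-1}$. Since $v\in V^{\beta-1}$, there is locally a polynomial $b$, all of whose roots are at most $1-\beta$, such that $b(s)v\in\sum_{j\ge1}\mathcal D_X[s]t^jv$. The right side lies in $\mathcal D_X[s]hf^s$. Hence
$$(s+1)\,b(s+1)\,hf^s\in\mathcal D_X[s]\,hf^{s+1}.$$
Multiply by $\bar f^s$ and iterate. This shows that every pole is a root of $(s+1)b(s+1)$ minus a nonnegative integer. $\square$

## 2. Regular Ideals

**2.1.** We identify $A$ with its dual. Let $\Phi$ be the Fourier–Mukai transform, normalized so that the derived fiber of $\Phi(\mathcal F(\Theta))$ at $a$ is $R\Gamma(A,\mathcal F(\Theta_a))$. By [13], it is an equivalence which takes the Pontryagin product $*$ to the derived tensor product, and
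$$\Phi(\mathcal O(\Theta))=\mathcal O(-\Theta),\qquad\Phi(\mathbb C_0)=\mathcal O.$$
On rational cohomology it induces isomorphisms $H^{2g-2j}\to H^{2j}$.

Let $I$ and $Z$ be as in (0.4), and put $S=\operatorname{Supp}\Phi(I(\Theta))$. This set is nonempty because $I\neq0$.

**2.2. Lemma.** *We have $Z-S\subset\Theta$ as sets.*

*Proof.* We must show that $R\Gamma(I(\Theta_a))=0$ if some point $z\in Z$ is not on $\Theta_a$. Regularity is invariant under translation, so we may assume $z=0$.

A surjection $\mathcal O(\Theta)\to\mathbb C_0$ induces a morphism
$$\varepsilon:\ I(\Theta)*\mathcal O(\Theta)\longrightarrow I(\Theta).$$
By regularity, the source is a vector bundle with fiber $H^0(I(\Theta+\Theta_y))$ at $y$. On this fiber, the composition of $\varepsilon$ with $I(\Theta)\subset\mathcal O(\Theta)$ is evaluation at $y$.

Every divisor in $|2\Theta|$ is symmetric. Hence every divisor in $|\Theta+\Theta_y|$ is invariant under $x\mapsto y-x$, and a section which vanishes at $0$ also vanishes at $y$. So the composition is zero. Since $\varepsilon$ is a morphism of sheaves, $\varepsilon=0$.

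The transform of $\mathcal O(\Theta)\to\mathbb C_0$ is a nonzero morphism $\mathcal O(-\Theta)\to\mathcal O$. Thus $\Phi(\varepsilon)$ is multiplication by the equation of $\Theta$ on $\Phi(I(\Theta))$. It is zero, so $S\subset\Theta$. $\square$

The trace argument in the next lemma goes back to Z. Ran [18]. See also [5], [25].

**2.3. Lemma.** *Let $\sum n_jZ_j$ be a cycle with rational coefficients, of dimension $e$ and class $w_e$. Let $T$ be an irreducible subvariety of dimension $m=g-1-e$ such that $Z_j+T\subset\Theta$ for all $j$. Then $[T]$ is a positive multiple of $w_m$.*

*Proof.* We may assume $m>0$. Give $U=H^0(A,\Omega^1_A)$ and its exterior powers the Hermitian metrics defined by $\theta$. An $i$-dimensional cycle defines a Hermitian form on $\bigwedge^iU$ by integration, and this form determines its class. The class $w_i$ gives a nonzero multiple of the metric. Let $\psi$ be the endomorphism of $\bigwedge^mU$ which represents the form of $T$. We have to show that $\psi$ is scalar.

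Take $\omega_1\in\bigwedge^eU$ and $\omega_2\in\bigwedge^mU$. If the addition map $Z_j\times T\to\Theta$ is dominant, it is generically finite, and we let $\tau_j$ be the trace of $\omega_1\boxtimes\omega_2$. Otherwise we put $\tau_j=0$. The form $\tau=\sum n_j\tau_j$ is holomorphic on a resolution of $\Theta$, so it belongs to $H^0(\omega_\Theta)=\bigwedge^{g-1}U$.

Pair $\tau$ with an arbitrary element of $\bigwedge^{g-1}U$, and use the projection formula. The nondominant maps pull this element back to zero. Pull-back by addition is the coproduct of $\bigwedge U$, which is adjoint to the exterior product. We obtain
$$\tau=C\,\omega_1\wedge\psi(\omega_2)$$
with a constant $C\ne0$.

Let $x\in\Theta$ be general, with $T_x\Theta=\ker\xi$. At every point above $x$, the tangent space of $T$ lies in $\ker\xi$. So $\tau$ vanishes at $x$ whenever $\omega_2\in\xi\wedge\bigwedge^{m-1}U$. This says that $\xi\wedge\omega_1\wedge\psi(\omega_2)=0$ for all $\omega_1$. Hence $\psi$ preserves $\xi\wedge\bigwedge^{m-1}U$.

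The Gauss map of $\Theta$ is dominant [1, §4.4], so this holds for all $\xi\in U$. Intersecting $m$ such subspaces, we see that every decomposable vector is an eigenvector of $\psi$. The Grassmannian is connected, so $\psi$ is scalar. $\square$

**2.4.** *Proof of* (0.4). Let $k=\operatorname{codim}S$. By (2.2), $k\ge1$. We have $\operatorname{ch}_j\Phi(I(\Theta))=0$ for $j<k$. Therefore $\operatorname{ch}_{g-j}I(\Theta)=0$ in the same range, that is,
$$\operatorname{ch}_{g-j}\mathcal O_Z(\Theta)=w_j\qquad(0\le j<k).\tag{2.4.1}$$
By Riemann–Roch, the left side is the class of a rational cycle supported on $Z$. In particular $e\ge k-1$.

Let $T$ be a component of $-S$ of codimension $k$. By (2.2), we can apply (2.3) to $T$ and the cycle given by (2.4.1) for $j=k-1$. So $[T]$ is a positive multiple of $\theta^k$. It follows that $Z'+T=A$ for every subvariety $Z'$ of dimension $k$. Since $Z+T\subset\Theta$, we get $e=k-1$. This proves the formula for the Chern character.

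The groups $H^i(I(\Theta_a))$ vanish for $i>e+1=k$, and all of them vanish outside a set of codimension $k$. So $I(\Theta)$ is a GV-sheaf.

The last step is as in [16]. By [9], [17], the transform of the derived dual $I(\Theta)^\vee$ is a sheaf placed in degree $g$. Its support has dimension $g-k$. By Mukai's inversion formula, $I(\Theta)^\vee$ has no cohomology in degree greater than $g-k$. Thus $\mathcal Ext^j(\mathcal O_Z,\mathcal O_A)=0$ for $j>g-e$, and $Z$ is Cohen–Macaulay of pure dimension $e$. $\square$

**2.5. Corollary.** *Let $I\subsetneq I'$ be regular ideals. Assume that $I'/I$ is a torsion-free sheaf on an integral subvariety $Z$. Then $I$ is the ideal of $Z$, and $I'/I$ has rank one. If $I'\ne\mathcal O_A$, then $\dim Z>\dim V(I')$.*

*Proof.* Suppose $I'\ne\mathcal O_A$. If $V(I)$ and $V(I')$ had the same dimension, (0.4) would give $\operatorname{ch}(I'/I)=0$, which is impossible. So in all cases $Z$ is the only component of $V(I)$ of maximal dimension. The scheme $V(I)$ is Cohen–Macaulay of pure dimension, and it is generically reduced because its class is primitive. Hence it equals $Z$. $\square$

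## 3. Adjoint Sheaves

**3.1.** *Proof of* (0.3). Assume $\tilde\alpha(\Theta)<2$. Refine the filtration $\tilde V^\beta$, $1<\beta\le2$, by the monodromy filtrations and the decompositions by strict support. We obtain a chain of ideals and a sequence of levels
$$\mathcal O_A=J_0\supsetneq J_1\supsetneq\dots\supsetneq J_r=\tilde V^2,\qquad\tilde\alpha(\Theta)=\beta_1\le\dots\le\beta_r<2.\tag{3.1.1}$$
Each $G_i=J_{i-1}/J_i$ is a sheaf as in (1.2), with $\beta=\beta_i$. Let $Z_i$ be its support.

The ideal $J_r=I_1(\Theta)$ is regular by the vanishing theorem for Hodge ideals on abelian varieties [14, §28]. By (1.2.2), all the $J_i$ are regular. By (2.5), $J_i$ is the ideal of $Z_i$, the sheaf $G_i$ has rank one, and
$$Z_1\subsetneq\dots\subsetneq Z_r=\{x:\tilde\alpha_x(\Theta)<2\}.$$
So (0.3) follows from (0.4). $\square$

Since $\Theta$ is normal, each $Z_i$ has codimension at least $3$. By (1.1.2), a component of $\operatorname{Sing}\Theta$ of codimension $3$ must equal $Z_r$. *Such a component is therefore unique, and symmetric.*

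**3.2. Proposition.** *Let $i$ be the first index with $e:=\dim Z_i>0$, and put $c=g-e$. Then*
$$\beta_i\ge\frac{2c}{c+1}\ge\frac32 .$$

*Proof.* Write $Z=Z_i$ and $G_i=\pi_*\mathcal O_Y(L)$ as in (1.2), and omit $\pi^*$ from the notation. The sheaf $G_i$ is either $\mathcal O_Z$ or the ideal of a point in $Z$.

If $e=1$, then $Z$ is a smooth curve of genus $g$ by the Matsusaka–Ran criterion [18]. Since $\deg L\le0$, (1.2.3) gives $2g-2\le\beta_ig$, as required.

Assume $e\ge2$. Outside at most one point, $\mathcal O_Z=G_i$ is a module over $\pi_*\mathcal O_Y$, so $Z$ is normal there. Hence $L\cdot\theta^{e-1}=0$. Put $d=\theta^e\cdot Z=g!/c!$. By Grothendieck–Riemann–Roch and (0.4),
$$\left(L+\theta-\tfrac12K_Y\right)\cdot\theta^{e-1}=w_{e-1}\cdot\theta^{e-1}=\frac d{c+1}.$$
Thus $K_Y\cdot\theta^{e-1}=2cd/(c+1)$. On the other hand, (1.2.3) gives $K_Y\cdot\theta^{e-1}\le\beta_id$. $\square$

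**3.3. Lemma.** *Let $Z$ be an integral subvariety of dimension $e>0$ whose ideal is regular, and let $p\in Z$. Then there is an effective $\mathbb Q$-Cartier divisor $D\equiv\theta|_Z$ such that $2D$ is Cartier and has a local equation in $\mathfrak m_p^4\mathcal O_Z$.*

*Proof.* If $e=1$, then $Z$ is smooth of degree $g$, and we take $D=gp$.

Let $e\ge2$. It suffices to find a section of $\mathcal O(2\Theta_p)$ whose restriction to $Z$ is nonzero and lies in $\mathfrak m_p^4\mathcal O_Z$. By regularity and (0.4), the sections vanishing on $Z$ form a subspace of codimension
$$\chi(\mathcal O_Z(2\Theta))=\sum_{j\le e}\binom gj.\tag{3.3.1}$$
In flat coordinates centered at $p$, and in a symmetric trivialization, all sections of $\mathcal O(2\Theta_p)$ are even. So vanishing to order $4$ at $p$ imposes at most $1+\binom{g+1}2=\sum_{j\le2}\binom gj$ conditions. This settles the case $e\ge3$.

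For $e=2$ we need to save one condition. It is enough to find a nonzero quadratic form $q\in I_Z+\mathfrak m_p^4$, since we may then allow the quadratic part of the section to be any multiple of $q$.

Let $T$ be a component of codimension $3$ of the set $S$ of (2.1). Then $Z\subset\Theta_a$ for $a\in T$. If some such $\Theta_a$ is smooth at $p$, we multiply its local equation by its reflection in $p$. The quadratic part of this even function is the required $q$.

Otherwise $p-T$ is a component of $\operatorname{Sing}\Theta$ of codimension $3$. It is symmetric by (3.1), so $2p-a\in T$ for $a\in T$. By [7], $\Theta_a$ has multiplicity exactly $2$ at $p$ for general $a\in T$. Both its local equation and the reflected equation vanish on $Z$. Their sum is even, and its quadratic part is the required $q$. $\square$

**3.4.** *Definition.* A *$\beta$-adjoint sheaf* is a sheaf $G=\pi_*\mathcal O_Y(L)$ together with the following data: a morphism $\pi:Y\to A$ from a smooth connected projective variety, and a relation
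$$L\equiv K_Y+B+M-\beta\,\pi^*\theta .$$
Here $\beta\in\mathbb Q$, the $\mathbb Q$-divisor $M$ is nef and big, and $B$ is a $\mathbb Q$-divisor with simple normal crossings and coefficients in $[0,1)$. Such a sheaf is torsion-free on $\pi(Y)$. If $\beta\le2$, it satisfies (1.2.2) by the Kawamata–Viehweg vanishing theorem.

Fix a point $p\ne\pi(Y)$ with ideal $\mathfrak m$. For rational $\eta\ge0$ we put
$$G(\mathfrak m^\eta)=\pi_*\big(\mathcal O_Y(L)\otimes\mathcal J(B;(\mathfrak m\mathcal O_Y)^\eta)\big)\subset G,$$
where $\mathcal J$ is the multiplier ideal.

By (1.2.3), $G_i$ is $\beta$-adjoint for every rational $\beta>\beta_i$, with the same $L$ and $B$. The proof of the next proposition uses the standard cutting and tie-breaking technique for multiplier ideals. See [12, Chapters 9 and 10].

**3.5. Proposition.** *Let $I\subset I'\subset\mathfrak m$ be regular ideals such that $G=I'/I$ is nonzero and $\beta$-adjoint. Then $\dim\operatorname{Supp}G>0$, and*
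$$G(\mathfrak m^\eta)=G\qquad\text{if }\ \beta+\eta/2\le2 .$$

*Proof.* By (2.5), $Z=\pi(Y)$ has positive dimension and has ideal $I$. In particular $p\in Z$. We prove the equality by induction on $\dim Y$.

Let $D$ be the pull-back to $Y$ of a divisor given by (3.3). After blowing up, we may assume that $\mathfrak m\mathcal O_Y=\mathcal O_Y(-E)$ and that $B+D+E$ has simple normal crossing support. This changes neither $G$ nor $G(\mathfrak m^\eta)$. We have $D\ge2E$.

After a further blow-up, we move a small effective divisor from $M$ to $B$. In this way we arrange that $M$ is ample, and that for each $s\in(0,\eta/2]$ at most one component of $D$ has an integral coefficient in $B+sD$. This leaves $G$ unchanged and can only decrease $G(\mathfrak m^\eta)$.

For rational $s\in[0,\eta/2]$, put
$$L_s=L-\lfloor B+sD\rfloor,\qquad G^s=\pi_*\mathcal O_Y(L_s).$$
The sheaf $G^s$ is $(\beta+s)$-adjoint, so its inverse image in $I'$ is a regular ideal. We have $G^0=G$, and $G^{\eta/2}\subset G(\mathfrak m^\eta)$ because $D\ge2E$. It is therefore enough to show that at each jump $s\in(0,\eta/2]$,
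$$G^{s-0}\subset G^s+G(\mathfrak m^\eta).\tag{3.5.1}$$

At such a jump $L_{s-0}=L_s+Y'$ for a single prime divisor $Y'$. Since $R^1\pi_*\mathcal O_Y(L_s)=0$, we have
$$G':=G^{s-0}/G^s=\pi_*\mathcal O_{Y'}(L_s+Y').$$
By adjunction, $G'$ is $(\beta+s)$-adjoint, with boundary $\{B+sD\}|_{Y'}$. It is a quotient of two regular ideals contained in $\mathfrak m$. We may assume $G'\ne0$. Then $\dim\pi(Y')>0$ by (2.5), so $Y'$ is not a component of $E$. With $\eta'=\eta-2s$, the inductive hypothesis gives $G'(\mathfrak m^{\eta'})=G'$.

Put $L'=L-\lfloor B+sD+\eta'E\rfloor$. As $-E$ is $\pi$-nef, we have $R^1\pi_*\mathcal O_Y(L')=0$. So the morphism
$$\pi_*\mathcal O_Y(L'+Y')\longrightarrow\pi_*\mathcal O_{Y'}(L'+Y')=G'(\mathfrak m^{\eta'})=G'$$
is surjective. Moreover
$$L'+Y'\le L-\lfloor B+\eta E\rfloor .$$
Along $Y'$ this holds because the coefficient of $B+sD$ is a positive integer. Along the other components it follows from $sD+\eta'E\ge\eta E$. Hence $\pi_*\mathcal O_Y(L'+Y')\subset G(\mathfrak m^\eta)$, and (3.5.1) follows. $\square$

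## 4. Proof of the Bound

**4.1.** *Reduction to a point center.* If $g\le3$, then $A$ is a Jacobian. In this case $\Theta$ is smooth, or $g=3$ and $\Theta$ has one ordinary double point. So (0.1) holds, and we assume $g\ge4$.

If $\operatorname{Sing}\Theta$ has a component of codimension $3$, then $\tilde\alpha(\Theta)\le3/2$ by (1.1.2). It remains to assume $\alpha:=\tilde\alpha(\Theta)\le3/2$, and to show that $\alpha=3/2$ and that such a component exists.

We use the chain (3.1.1). If $\beta_i=\alpha$ for some $i$ with $\dim Z_i>0$, both assertions follow from (3.2). Otherwise $Z_1$ is a point $p$, we have $J_1=\mathfrak m$, and (3.2) gives
$$\alpha\le\tfrac32\le\beta_i,\qquad\alpha<\beta_i\qquad(2\le i\le r).\tag{4.1.1}$$
We show that this is impossible. From now on $X$ is a small neighborhood of $p$, and $f$ is an equation of $\Theta$ on $X$. Note that $\tilde\alpha_p(f)=\alpha\in(1,2)$.

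**4.2.** *A polar line.* Blow up $p$, with exceptional divisor $E_0$. Then take a log resolution of $f$ which is an isomorphism outside the strict transform of $\Theta$. For each component $E_j$ of the total transform, let $N_j$ and $m_j$ be the orders of $f$ and $\mathfrak m$ along $E_j$, and let $\nu_j$ be its log discrepancy. For $j\ne0$, the center of $E_j$ on the first blow-up lies in the strict transform of $\Theta$. So $N_j>2m_j$, and
$$\lambda_0:=\max_{j\ne0}\ m_j/N_j<\tfrac12 .$$

Let $\ell$ be a general linear combination of local coordinates centered at $p$. The same morphism is a log resolution of $f\ell$, and $\ell$ has order $m_j$ along $E_j$. For a holomorphic function $h$ and a test form $\varphi$, put
$$\mathcal Z_h(s,\epsilon;\varphi)=\int_Xh\,|f|^{2s}|\ell|^{2\epsilon}\varphi .$$
Computing on the resolution, we see that this function is meromorphic on $\mathbb C^2$. Its polar set is a union of lines of the form $\epsilon=-1-n$ or $N_js+m_j\epsilon+\nu_j+n=0$, with $n\in\mathbb N$.

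By the theorem of D. Davis, A. Lőrincz and R. Yang [4], the negative of the minimal exponent is a pole of $|f|^{2s}$. So there are test forms $\varphi$, supported arbitrarily close to $p$, for which $\mathcal Z_1$ is not holomorphic at $(-\alpha,0)$. A polar line passes through this point. It does not come from $E_0$ if $N_0=2$, because then $\nu_0/N_0=g/2\ge2$. If $N_0\ge3$, we replace $\lambda_0$ by $\max(\lambda_0,1/3)$. In either case $\lambda_0<1/2$, and $\mathcal Z_1(s,\epsilon;\varphi)$ has a polar line
$$s=-\alpha-\lambda\epsilon,\qquad0\le\lambda\le\lambda_0.\tag{4.2.1}$$

**4.3.** *Decomposition of $\ell$.* Choose a rational number $\gamma$ with
$$\alpha+\lambda_0<\gamma<\alpha+\tfrac12 .$$
By (1.1.3), after shrinking $X$ we have $\operatorname{lct}(f|_{\ell=0})\ge\alpha-\frac12>\gamma-1$. On the cover $X_k$ of (1.3), the restriction of $f_k$ to $u=0$ is $f|_{\ell=0}$, and the cover is étale elsewhere. Hence $\operatorname{lct}(f_k)>\gamma-1$ for all $k$. So (1.3) and (1.4) apply at every level $\beta\in(1,\gamma]$, on all these covers and for the maps $X_{kk'}\to X_k$.

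Let $i\ge2$ with $\beta_i<\gamma$. By (4.1.1) and $\lambda_0<1/2$, we have $\alpha+\lambda_0(2\beta_i-3)<\beta_i$. So there is a rational number $\eta_i$ such that
$$0\le\eta_i<4-2\beta_i\le1,\qquad\alpha+\lambda_0(1-\eta_i)<\beta_i .$$
Proposition (3.5) gives $G_i(\mathfrak m^{\eta_i})=G_i$. Since $\ell$ is general and $\eta_i<1$, we may replace $\mathfrak m$ by $\ell$ in the multiplier ideal. By the description of the Hodge norm in (1.2), $|\ell|^{-\eta_i}\sigma$ is therefore locally $L^2$ for every section $\sigma$ of $G_i$ near $p$.

Fix $k$ such that all $k\eta_i$ are integers. Start with $\ell\in J_1$, and apply (1.3)(ii) successively to $G_2,G_3,\dots$ until the remainder lies in $\tilde V^\gamma$. To the remainder apply (1.3)(i). The pull-back of a generator of $\omega_X$ is $u^{k-1}$ times a generator of $\omega_{X_k}$. We thus write $\ell$, near $p$, as a finite sum of functions $h$, each of which satisfies
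$$h\,u^{k-1-k\eta}\in\tilde V^\beta\mathcal O_{X_k},\qquad\alpha+\lambda_0(1-\eta)<\beta\le\gamma,\tag{4.3.1}$$
where $(\beta,\eta)$ is one of the pairs $(\beta_i,\eta_i)$ or the pair $(\gamma,0)$.

**4.4.** *End of the proof of* (0.1). Let $h$ satisfy (4.3.1), and let $\epsilon\ge-\eta$ be rational. Take a multiple $K$ of $k$ with $K\epsilon\in\mathbb Z$, and let $u$ now denote the coordinate on $X_K$. By (1.3)(i), applied to $X_K\to X_k$, the first relation of (4.3.1) holds with $K$ in place of $k$. Since $\tilde V^\beta$ is an ideal, we get
$$hu^n\in\tilde V^\beta\mathcal O_{X_K},\qquad n=K-1+K\epsilon\ge0 .$$
Up to a constant, $\mathcal Z_h(s,\epsilon;\varphi)$ is the integral on $X_K$ of $hu^n|f_K|^{2s}$ against a test form, into which the factor $\bar u^n$ is absorbed. So (1.4) shows that
$$\mathcal Z_h(\,\cdot\,,\epsilon;\varphi)\ \text{ has no pole in }(-\beta,-1)\tag{4.4.1}$$
for every test form $\varphi$ and every rational $\epsilon\ge-\eta$.

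Now take $\varphi$ as in (4.2), supported where the decomposition of $\ell$ is valid. Then
$$\mathcal Z_1(s,\epsilon+1;\varphi)=\mathcal Z_\ell(s,\epsilon;\bar\ell\varphi)=\sum_h\mathcal Z_h(s,\epsilon;\bar\ell\varphi).$$
By (4.2.1), one of the summands has the polar line $s=-\alpha-\lambda(1+\epsilon)$. For all $\epsilon$ outside a discrete set, this summand has a pole at that value as a function of $s$. Choose such an $\epsilon$, rational and slightly larger than $-\eta$. By (4.3.1),
$$1<\alpha+\lambda(1+\epsilon)<\beta .$$
This contradicts (4.4.1). So (4.1.1) cannot occur, and Theorem (0.1) is proved. $\square$

## References

[1] C. Birkenhake and H. Lange, *Complex Abelian Varieties*, 2nd ed., Springer, 2004.

[2] Y. Brunebarbe, Semi-positivity from Higgs bundles, arXiv:1707.08495.

[3] N. Budur and M. Saito, Multiplier ideals, $V$-filtration, and spectrum, J. Algebraic Geom. 14 (2005), 269–282.

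[4] D. Davis, A. C. Lőrincz and R. Yang, Archimedean zeta functions, singularities, and Hodge theory, arXiv:2412.07849.

[5] O. Debarre, Minimal cohomology classes and Jacobians, J. Algebraic Geom. 4 (1995), 321–335.

[6] B. Dirks and M. Mustaţă, Minimal exponents of hyperplane sections: a conjecture of Teissier, J. Eur. Math. Soc. 25 (2023), 4813–4840.

[7] L. Ein and R. Lazarsfeld, Singularities of theta divisors and the birational geometry of irregular varieties, J. Amer. Math. Soc. 10 (1997), 243–258.

[8] O. Fujino and T. Fujisawa, On semipositivity theorems, Math. Res. Lett. 26 (2019), 1359–1382.

[9] C. Hacon, A derived category approach to generic vanishing, J. Reine Angew. Math. 575 (2004), 173–187.

[10] Y. Kawamata, Characterization of abelian varieties, Compos. Math. 43 (1981), 253–276.

[11] J. Kollár, *Shafarevich Maps and Automorphic Forms*, Princeton Univ. Press, 1995.

[12] R. Lazarsfeld, *Positivity in Algebraic Geometry II*, Springer, 2004.

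[13] S. Mukai, Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves, Nagoya Math. J. 81 (1981), 153–175.

[14] M. Mustaţă and M. Popa, Hodge ideals, Mem. Amer. Math. Soc. 262 (2019), no. 1268.

[15] M. Mustaţă and M. Popa, Hodge ideals for $\mathbb Q$-divisors, $V$-filtration, and minimal exponent, Forum Math. Sigma 8 (2020), e19.

[16] G. Pareschi and M. Popa, Generic vanishing and minimal cohomology classes on abelian varieties, Math. Ann. 340 (2008), 209–222.

[17] G. Pareschi and M. Popa, GV-sheaves, Fourier–Mukai transform, and generic vanishing, Amer. J. Math. 133 (2011), 235–271.

[18] Z. Ran, On subvarieties of abelian varieties, Invent. Math. 62 (1981), 459–479.

[19] M. Saito, Modules de Hodge polarisables, Publ. RIMS, Kyoto Univ. 24 (1988), 849–995.

[20] M. Saito, On Kollár's conjecture, Proc. Sympos. Pure Math. 52, Part 2 (1991), 509–517.

[21] M. Saito, On $b$-function, spectrum and rational singularity, Math. Ann. 295 (1993), 51–74.

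[22] M. Saito, Hodge ideals and microlocal $V$-filtration, arXiv:1612.08667.

[23] C. Schnell and R. Yang, Higher multiplier ideals, arXiv:2309.16763.

[24] C. Schnell and R. Yang, Hodge modules and singular Hermitian metrics, Math. Z. 303 (2023).

[25] S. Schreieder, Decomposable theta divisors and generic vanishing, Int. Math. Res. Not. (2017), 4984–5009.
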